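\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newcommand{\real}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\graph}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[ISOPERIMETRY WITHOUT CONJUGATE POINTS]{A POLYNOMIAL ISOPERIMETRIC INEQUALITY FOR SPACES WITH NO CONJUGATE POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The fundamental group of a closed Riemannian manifold with no conjugate points has a polynomially bounded Dehn function, with exponent depending only on the dimension, and all of its asymptotic cones are simply connected. The best bound previously known, due to Ivanov--Kapovitch, was exponential. The proof uses only the continuity of geodesics and the finiteness of the covering dimension, so it applies equally to length spaces.
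\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, locally simply connected length space of finite covering dimension $d$. Assume that $X$ has \textbf{no conjugate points}, meaning that its universal cover is uniquely geodesic. Closed manifolds with a Riemannian or reversible Finsler metric without conjugate points are the main examples. The \textbf{Dehn function} of a finite presentation assigns to $\ell$ the least $N$ such that every word of length at most $\ell$ representing the identity is freely equal to a product of at most $N$ conjugates of relators and their inverses. Ivanov--Kapovitch \cite[\S 6]{IvanovKapovitch2014} proved that, when $X$ is Riemannian, the Dehn function of $\pi_1(X)$ is at most exponential, and they raised the problem of matching the quadratic bound that holds under nonpositive curvature. No subexponential bound appears to have been known. The purpose of this paper is to prove a polynomial one.

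\begin{theorem}\label{polynomial}
    The Dehn function of $\pi_1(X)$ is $O(\ell^\alpha)$, where $\alpha = 2^{d+1} \ln(2d+2)$.
\end{theorem}

\noindent In particular, the word problem for $\pi_1(X)$ is in NP. The exponent $2$ expected in \cite{IvanovKapovitch2014} is not obtained here, and that sharper statement remains open.

Papasoglu \cite{Papasoglu1996} showed that a quadratic Dehn function forces the asymptotic cones of a group to be simply connected. By examples of Bridson \cite{Bridson1999}, a polynomial one does not. Nevertheless, the proof of Theorem \ref{polynomial} gives this conclusion as well.

\begin{theorem}\label{cones}
    Every asymptotic cone of $\pi_1(X)$ is simply connected.
\end{theorem}

\noindent Neither theorem can be proved by passing to a nonpositively curved metric. A recent preprint of OpenAI \cite{OpenAI2026} constructs a closed $3$-manifold with no conjugate points whose fundamental group acts geometrically on no proper CAT(0) space.

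Most earlier restrictions on $\pi_1(X)$ concern its subgroups. By work of Croke--Schroeder \cite{CrokeSchroeder1986} and Lebedeva \cite{Lebedeva2002}, finitely generated Abelian subgroups are undistorted, and in the smooth case centralizers virtually split \cite{IvanovKapovitch2014}. Even for closed aspherical manifolds, such properties do not imply a polynomial bound, as a standard kind of example shows (cf. \cite{BBMS1997}). Let $\phi$ be an orientation-preserving diffeomorphism of a closed oriented surface $\Sigma$, in a pseudo-Anosov class, with eigenvectors $\xi,\zeta \in H^1(\Sigma;\real)$ of eigenvalues $\lambda > 1$ and $1/\lambda$. Let $M$ be the mapping torus of $\phi \times \phi$. Its fundamental group embeds in a product of two closed hyperbolic $3$-manifold groups and inherits the above properties. The invariant class $\xi \times \zeta$ extends to a closed $2$-form on $M$. Choose $a,b \in \pi_1(\Sigma)$ with $\xi(a)\zeta(b) \neq 0$. The elements $(\phi_*^n a,1)$ and $(1,\phi_*^{-n}b)$ commute and have length $O(n)$. Any disk spanning their commutator closes up to a torus over which the form integrates to $\pm\lambda^{2n}\xi(a)\zeta(b)$, so its area is exponential in $n$.

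Theorems \ref{polynomial} and \ref{cones} are proved in the second section, by dividing each long loop into $2d+2$ loops that are shorter by a definite factor. That such a division suffices is due to Gromov \cite[\S 5.F]{Gromov1993} and Papasoglu \cite{Papasoglu1996}. It is found by showing that a loop with no such division would give rise to $d+1$ topologically independent functions on the universal cover. The third section deduces an inequality for Riemannian area that requires no group action.

\section{Proofs of Theorems \ref{polynomial} and \ref{cones}}

Rescale $X$ to have diameter at most $1$, and denote by $Y$ its universal cover. For $x,y \in Y$, let $\sigma(x,y,\cdot) : [0,1] \to Y$ be the minimizing geodesic from $x$ to $y$, parameterized with constant speed. Since $Y$ is proper and uniquely geodesic, the Arzel\`a--Ascoli theorem implies that $\sigma$ is continuous. Each compact subset of $Y$ is a finite union of compact sets that embed in $X$, so it has covering dimension at most $d$. These two facts are all that the proof of Lemma \ref{division} will use.

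A \textbf{chain} of length $|u| = n$ is a sequence $u = (u_0,\ldots,u_n)$ in $Y$ with $\dist(u_i,u_{i+1}) \leq 1$ for each $i$. It is \textbf{closed} if $u_0 = u_n$. Chains of length $n$ are topologized as a subset of $Y^{n+1}$. Concatenation is written as a product and reversal as an inverse. Let $\graph$ be the abstract graph with vertex set $Y$ in which distinct points are adjacent when their distance is at most $1$. A chain determines an edge path in $\graph$, in which stationary steps are ignored. Write $u \simeq v$ if the edge paths of $u$ and $v$ are homotopic in $\graph$ relative to their endpoints, that is, if they agree after cancelling backtracks.

For a closed chain $w$ and $r > 0$, let $N_r(w) \in \{0,1,\ldots,\infty\}$ be the least $N$ for which
\[
    w \simeq (a_1 v_1 a_1^{-1}) \cdots (a_N v_N a_N^{-1})\textrm{,}
\]
where the $a_i$ are chains and the $v_i$ are closed chains of length at most $r$. If $u$ and $u'$ have the same endpoints, then $aub \simeq (a u u'^{-1} a^{-1})(au'b)$. Thus, for a closed chain $aub$,
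\begin{equation}\label{exchange}
    N_r(aub) \leq N_r(au'b) + 1 \quad \textrm{whenever } |u| + |u'| \leq r\textrm{.}
\end{equation}
Throughout, $k = d + 1$, so that $\alpha = 2^k \ln(2k)$.

\begin{lemma}\label{division}
    Let $m$ be a positive integer, $n = 2^k m$, and $r = 2(n-m) + 1$. Then $N_r(w) \leq 2k$ for every closed chain $w$ of length $2n$.
\end{lemma}

\noindent The theorems will be deduced first. Set $\theta = 1 - 2^{-k}$. By repeating its last point, a closed chain of length at most $\ell$ may be given length $2n \leq \ell + 2^{k+1}$ for some $n$ as in Lemma \ref{division}. In that case, $r = 2n\theta + 1 \leq \theta\ell + 2^{k+1}$. Since $2^{k+1}/(1-\theta) = 2^{2k+1}$, applying the lemma through $i$ generations shows that
\begin{equation}\label{iterate}
    N_{\theta^i \ell + 2^{2k+1}}(w) \leq (2k)^i \quad \textrm{whenever } |w| \leq \ell\textrm{.}
\end{equation}
Let $R = 2^{2k+1} + 1$. If $\ell \geq 1$ and $i = \lceil 2^k \ln \ell \rceil$, then $\theta^i \ell \leq e^{-i/2^k} \ell \leq 1$, so
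\begin{equation}\label{coarse area}
    N_R(w) \leq 2k\ell^\alpha \quad \textrm{whenever } |w| \leq \ell\textrm{.}
\end{equation}

Let $\Gamma = \pi_1(X)$ act on $Y$ by deck transformations, and fix $o \in Y$. For each $y \in Y$, choose $\gamma(y) \in \Gamma$ with $\dist(y,\gamma(y)o) \leq 1$, taking $\gamma(go) = g$ for all $g \in \Gamma$. The set $S = \{ g \in \Gamma : \dist(o,go) \leq 3 \}$ is finite. Orient the edges of $\graph$ arbitrarily, and label the edge from $y$ to $y'$ with the letter $\gamma(y)^{-1}\gamma(y') \in S$. Reading labels, with formal inverses for edges crossed backward, assigns to each chain $u$ from $y$ to $y'$ a word $\psi(u)$ of length at most $|u|$ that represents $\gamma(y)^{-1}\gamma(y')$. In particular, $S$ generates $\Gamma$. The map $\psi$ respects products and inverses, turns $\simeq$ into free equality, and takes closed chains to \textbf{null words}, that is, words representing the identity.

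Suppose $W$ is a null word of length $\ell \geq 1$, and let $g_i \in \Gamma$ be represented by its first $i$ letters. Join $g_{i-1}o$ to $g_i o$ by a chain $c_i$ of length $3$. Then $w = c_1 \cdots c_\ell$ is a closed chain of length $3\ell$, and $\psi(c_i)$ represents the same element of $\Gamma$ as the $i$-th letter of $W$. Replacing a block of $q$ consecutive letters of $W$ with the corresponding words $\psi(c_i)$ therefore amounts to multiplying by one conjugate of a null word of length at most $4q$.

Replace the letters one at a time, and apply \eqref{coarse area} to $w$. This expresses $W$ as a product of at most $\ell + 2k(3\ell)^\alpha$ conjugates of null words of length at most $R$. Those finitely many words are consequently defining relators for $\Gamma$, and Theorem \ref{polynomial} is proved.

Theorem \ref{cones} uses the following criterion of Gromov and Papasoglu \cite{Papasoglu1996}; see \cite{Riley2003} for this formulation. All asymptotic cones of a finitely generated group are simply connected if there exists $K$ such that every null word of sufficiently large length $\ell$ is freely equal to a product of at most $K$ conjugates of null words of length at most $\ell/2$. To verify it, pass from $W$ to $\psi(w)$ in nine blocks of at most $\lceil \ell/9 \rceil$ letters each. Then apply \eqref{iterate} to $w$ with $i = 2^{k+1}$, for which $\theta^i \leq e^{-2} < 1/7$. The null words that appear have length at most
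\[
    \max \big\{ 4\lceil \ell/9 \rceil,\ 3\ell/7 + 2^{2k+1} \big\}\textrm{,}
\]
which is less than $\ell/2$ for large $\ell$. So the criterion holds with $K = 9 + (2k)^{2^{k+1}}$.

It remains to prove Lemma \ref{division}. Two known facts are needed. The first is a version for chains of the usual straightening homotopy, which also underlies the exponential bound in \cite[\S 6]{IvanovKapovitch2014}.

\begin{lemma}\label{straightening}
    To chains $u$ and $v$ of length $n$ with the same endpoints and to $s \in [0,1]$, one may assign a chain $H_s(u,v)$ of length $n$ with those endpoints, continuously in $(u,v,s)$, so that $H_0(u,v) = u$ and $H_1(u,v) = v$.
\end{lemma}

\begin{proof}
    Extend $u$ to a $1$-Lipschitz path $\bar{u} : [0,n] \to Y$ by setting $\bar{u}(i+t) = \sigma(u_i,u_{i+1},t)$ for $0 \leq t \leq 1$. For $\tau \in [0,n]$, define
    \[
        (T_\tau u)_i = \begin{cases} \sigma(u_0,\bar{u}(\tau),i/\tau) & \textrm{if } i < \tau\textrm{,}\\ u_i & \textrm{if } i \geq \tau\textrm{.} \end{cases}
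    \]
    Since $\dist(u_0,\bar{u}(\tau)) \leq \tau$, these are the values at the integers of a $1$-Lipschitz path from $u_0$ to $u_n$, so they form a chain. Its initial point is always $u_0$, and for $i \geq 1$ the two formulas agree at $\tau = i$. Hence $T_\tau u$ is continuous in $(u,\tau)$. Moreover, $T_0 u = u$, while $T_n u$ depends only on the endpoints of $u$. Let $H_s(u,v)$ be $T_{2ns}u$ for $s \leq 1/2$ and $T_{2n(1-s)}v$ for $s \geq 1/2$.
\end{proof}

\noindent The second is the Eilenberg--Otto theorem on partitions \cite[Theorem 1.7.9]{Engelking1978}, with each partition written as the zero set of a function.

\begin{lemma}\label{partitions}
    Let $Z$ be a compact metric space of covering dimension at most $d$. For $1 \leq j \leq d+1$, let $E_j$ and $F_j$ be disjoint closed subsets of $Z$. Then there exist continuous functions $\varphi_1,\ldots,\varphi_{d+1} : Z \to \real$ with no common zero such that $\varphi_j$ is positive on $E_j$ and negative on $F_j$.
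\end{lemma}

\noindent The plan is to deform half of $w$ toward the other half, and to do so $k$ times in succession, advancing the starting point by $n/2$, then $n/4$, and so on. With this spacing, a single point of the last chain determines the value of $N_r$ on every intermediate chain, up to an error of $2$. A degree argument then compares $k$ with the dimension of $Y$. Dibble \cite{Dibble2018} used a comparison of that kind to bound the ranks of Abelian subgroups of $\pi_1(X)$.

\begin{proof}[Proof of Lemma \ref{division}]
    For $0 \leq j \leq k$, let $t_j = n - 2^{-j}n$. These are integers satisfying
    \[
        0 = t_0 < t_1 < \cdots < t_k = n - m\textrm{.}
    \]
    For $s = (s_1,\ldots,s_k) \in [0,1]^k$, define closed chains $w^0(s),\ldots,w^k(s)$ of length $2n$ as follows. Set $w^0(s) = w$. Given $w^{j-1}(s)$, write it as $aub$, where $|a| = t_{j-1}$ and $|u| = n$. The chain $a^{-1}b^{-1}$ has length $n$ and the same endpoints as $u$, so one may set
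    \[
        w^j(s) = a \, H_{s_j}(u,a^{-1}b^{-1}) \, b\textrm{.}
    \]
    By Lemma \ref{straightening}, each $w^j(s)$ is continuous in $s$. Let $A_j(s) = N_r(w^j(s))$. When $s_j = 0$, the $j$-th step changes nothing, and when $s_j = 1$ it produces the chain $aa^{-1}b^{-1}b$. Therefore,
    \begin{equation}\label{faces}
        A_j(s) = A_{j-1}(s) \ \textrm{ if } s_j = 0\textrm{,} \qquad A_j(s) = 0 \ \textrm{ if } s_j = 1\textrm{.}
    \end{equation}
    The $j$-th step moves only points whose indices lie strictly between $t_{j-1}$ and $t_{j-1} + n$. Since the $t_j$ increase, it follows for $1 \leq j \leq k$ that
    \begin{equation}\label{frozen}
    \begin{aligned}
        w^j(s)_i &= w_i && \textrm{if } i = 0 \textrm{ or } i \geq t_{j-1} + n\textrm{,}\\
        w^j(s)_i &= w^k(s)_i && \textrm{if } i \leq t_j\textrm{.}
    \end{aligned}
    \end{equation}

    Define a continuous map $p : [0,1]^k \to Y$ by $p(s) = w^k(s)_{t_k}$. The main point is that, for $1 \leq j \leq k$,
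    \begin{equation}\label{memory}
        A_j(s) \leq A_j(s') + 2 \quad \textrm{whenever } \dist(p(s),p(s')) \leq 1\textrm{.}
    \end{equation}
    To see this, cut $w^j(s)$ at the indices $t_j$ and $t_{j-1} + n$, and write it accordingly as $xyb$. Let $z$ be the part of $w^k(s)$ between the indices $t_j$ and $t_k$. By \eqref{frozen}, $x$ begins at $w_0$, the chain $b$ does not depend on $s$, and $z$ runs from the last point of $x$ to $p(s)$. Hence
    \[
        w^j(s) \simeq (xz)(z^{-1}y)b\textrm{.}
    \]
    Here $|xz| = t_k = n - m$, and
    \[
        |z^{-1}y| = (t_k - t_j) + (t_{j-1} + n - t_j) = (2^{-j}n - m) + (n - 2^{-j}n) = n - m\textrm{.}
    \]
    Define $x'$, $y'$, and $z'$ in the same way from $s'$, and let $c$ be the chain $(p(s),p(s'))$ of length $1$. Replace $xz$ with $x'z'c^{-1}$, and then replace $c^{-1}z^{-1}y$ with $z'^{-1}y'$. Each replacement exchanges two chains with the same endpoints and with total length $2(n-m) + 1 = r$. The result is $x'z'z'^{-1}y'b \simeq w^j(s')$. Two applications of \eqref{exchange} now give \eqref{memory}.

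    Suppose that $N_r(w) \geq 2k + 1$, the value $\infty$ being allowed. Let $Z = p([0,1]^k)$ and $\mu_j = 2(k - j)$. For $1 \leq j \leq k$, define closed subsets of $Z$ by
    \[
        E_j = \overline{\{ p(s) : A_j(s) \geq \mu_j + 3 \}} \quad \textrm{and} \quad F_j = \overline{\{ p(s) : A_j(s) \leq \mu_j \}}\textrm{.}
    \]
    By \eqref{memory}, each point of $E_j$ is at distance at least $1$ from each point of $F_j$. Let $\varphi_1,\ldots,\varphi_k$ be given by Lemma \ref{partitions}, and set $f_j = \varphi_j \circ p$. The $f_j$ are continuous functions on $[0,1]^k$ with no common zero. They have the following properties.
    \begin{enumerate}
        \item[(i)] If $s_j = 1$, then $f_j(s) < 0$.
        \item[(ii)] If $s_1 = 0$, then $f_1(s) > 0$.
        \item[(iii)] If $j \geq 2$, $s_j = 0$, and $f_{j-1}(s) = 0$, then $f_j(s) > 0$.
    \end{enumerate}
    All three follow from \eqref{faces}. In (i), $A_j(s) = 0 \leq \mu_j$, so $p(s) \in F_j$. In (ii), $A_1(s) = N_r(w) \geq \mu_1 + 3$, so $p(s) \in E_1$. In (iii), $p(s) \notin F_{j-1}$, so
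    \[
        A_j(s) = A_{j-1}(s) \geq \mu_{j-1} + 1 = \mu_j + 3
    \]
    and $p(s) \in E_j$.

    For $j \geq 2$, property (iii) shows that $|f_{j-1}|$ is bounded away from zero on the compact set where $s_j = 0$ and $f_j \leq 0$. Let $h_1 = f_1$ and, for $j \geq 2$,
    \[
        h_j(s) = f_j(s) + \Lambda (1 - s_j) |f_{j-1}(s)|\textrm{.}
    \]
    If the constant $\Lambda$ is large enough, each $h_j$ is positive on the face $s_j = 0$ and negative on the face $s_j = 1$. By the Poincar\'e--Miranda theorem, $k$ continuous functions on $[0,1]^k$ with these signs have a common zero. At that point, $f_1 = h_1 = 0$, and inductively $f_j = h_j = 0$ for every $j$. This contradicts the choice of the $\varphi_j$. Thus $N_r(w) \leq 2k$.
\end{proof}

\section{Filling area in the Riemannian setting}

Inequality \eqref{coarse area} holds in any metric space that admits a continuous choice of minimizing geodesics and whose compact subsets have covering dimension at most $d$. In particular, it holds in every complete and simply connected $d$-dimensional Riemannian manifold with no conjugate points, whatever its curvature. A lower curvature bound controls the areas of the short loops, which leads to the following.

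\begin{theorem}\label{area}
    Let $Y$ be a complete and simply connected $d$-dimensional Riemannian manifold with no conjugate points and with sectional curvature at least $-1$. Then each Lipschitz loop of length $\ell$ in $Y$ bounds a Lipschitz disk of area at most $C(\ell^2 + \ell^\alpha)$, where $C$ depends only on $d$.
\end{theorem}

\noindent Short loops are filled by coning, using the Riccati estimate of Green \cite{Green1958}.

\begin{lemma}\label{coning}
    Each Lipschitz loop of length $\ell$ in such a manifold bounds a Lipschitz disk of area at most $\ell(e^{\ell/2} - 1)$.
\end{lemma}

\begin{proof}
    Let $c$ be the loop and $x = c(0)$. Along a unit-speed ray from $x$, the shape operators $U(t)$ of the spheres about $x$ are defined for all $t > 0$. For a parallel unit normal field $V$, the Riccati equation shows that $u = \langle UV,V \rangle$ satisfies
    \[
        u' \leq 1 - |UV|^2 \leq 1 - u^2\textrm{.}
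    \]
    If $u$ were ever less than $-1$, it would reach $-\infty$ in finite time. Hence all eigenvalues of $U$ are at least $-1$. A normal Jacobi field $J$ with $J(0) = 0$ satisfies $J' = UJ$, so $|J(t)| \leq e^{\rho - t}|J(\rho)|$ for $0 < t \leq \rho$.

    Since $\exp_x$ is a diffeomorphism, the geodesics from $x$ to the points of $c$ sweep out a Lipschitz disk. The geodesic ending at $c(s)$ has length $\rho \leq \ell/2$. For almost every $s$ with $\rho > 0$, the normal part $J$ of its variation field satisfies $J(0) = 0$ and $|J(\rho)| \leq |c'(s)|$, and so
    \[
        \int_0^\rho |J(t)| \, dt \leq (e^{\ell/2} - 1)|c'(s)|\textrm{.}
    \]
    Integrating in $s$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
    When $\ell \leq 1$, Lemma \ref{coning} gives a disk of area at most $\ell^2$. Otherwise, cut the loop into $\lceil \ell \rceil$ arcs of length at most $1$. Their endpoints form a closed chain $w$. Each arc, together with the geodesic joining its endpoints, bounds a disk of area at most $2(e-1)$, so it remains to fill the geodesic polygon with vertices $w$.

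    Send each edge of $\graph$ to the corresponding geodesic segment in $Y$. By \eqref{coarse area}, the polygon becomes, after backtracks are inserted and deleted, a product of at most $2k\lceil \ell \rceil^\alpha$ conjugates of loops of length at most $R$. Backtracks and conjugating paths contribute no area, and each of those loops bounds a disk of area at most $Re^{R/2}$. The total area is therefore at most
    \[
        2(e-1)\lceil \ell \rceil + 2kRe^{R/2}\lceil \ell \rceil^\alpha\textrm{,}
    \]
    and $k$, $R$, and $\alpha$ depend only on $d$.
\end{proof}

The exponential growth of $\alpha$ with $d$ comes from the spacing of the $t_j$. Inequality \eqref{memory} requires each difference $t_j - t_{j-1}$ to exceed the sum of all later ones, and the chains are shortened only by the least such excess. A quadratic bound would follow if $\pi_1(X)$ were semihyperbolic, which is asked in \cite[\S 8]{IvanovKapovitch2014}. Between that bound and Theorem \ref{polynomial} lies the following problem.

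\begin{question}
    Can the exponent in Theorem \ref{polynomial} be chosen independently of $d$?
\end{question}

\end{document}
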